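\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\F}{\mathbb{F}_{p}}
\begin{document}
\title{Groups of prime exponent and their $5$-generator subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that a group of prime exponent is locally finite whenever its $5$-generator subgroups are finite. Thus Golod's examples, where all subgroups on $d$ generators are finite for an arbitrarily large $d$, have no counterpart of prime exponent. This strengthens theorems of Zel'manov and of Ren and Yue, in which the number of generators depends on the prime.\footnote{Primary 20F50, Secondary 20F45, 20E10, 20F40}
\end{abstract}

\section{Introduction}
\subsection{Some background}

Let $d$ be a positive integer. By a $d$-generator group we mean a group generated by at most $d$ elements, and we call a group {\it $d$-finite} if all its $d$-generator subgroups are finite. A locally finite group is $d$-finite for every $d$. In the other direction, Golod \cite{Go} constructed, for each $d$ and each prime $p$, an infinite finitely generated $p$-group that is $d$-finite. So no fixed number of generators detects local finiteness among periodic groups.

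Golod's groups have infinite exponent, and one is led to ask whether the same can happen when the exponent is a prime. Infinite finitely generated groups of exponent $p$ exist for all large $p$, by the work of Novikov and Adian \cite{Ad}. Are there, for every $d$, such groups of some prime exponent that are $d$-finite?

The question can also be put in terms of laws. By Kostrikin's theorem \cite{Ko} there is a largest finite $m$-generator group $B_{0}(m,p)$ of exponent $p$, and so the locally finite groups of exponent $p$ form a variety, the Kostrikin variety. One is asking whether the number of variables needed to define this variety is unbounded as $p$ varies.

Groups of exponent $2$ or $3$ are locally finite, and Vaughan-Lee \cite{VL} proved that every $3$-finite group of exponent $5$ is locally finite. For an arbitrary prime $p$, Zel'manov \cite{Ze} showed that there is an integer $r(p)$ such that all $r(p)$-finite groups of exponent $p$ are locally finite. Ren and Yue \cite{RY} have recently extended this to all exponents, with a computable function $r$. In both cases the bound depends on the exponent, and to our knowledge it has remained open whether this dependence is necessary. We will see that one can take $r(p)=5$ for all primes.

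\subsection{Left $3$-Engel elements and the main results}

Group commutators and Lie products are left normed, with $[x,y]=x^{-1}x^{y}$ in a group.

{\bf Definition}. An element $a$ of a group $G$ is {\it left $3$-Engel} if $[g,a,a,a]=1$ for all $g\in G$.

Jabara and Traustason \cite{JT} proved that the normal closure of a left $3$-Engel element of odd order is locally nilpotent. No finiteness condition on $G$ is needed for this, and so our task is to find one such element. Our main results are the following.

\begin{theo}\label{t1}
Every non-trivial $5$-finite group of prime exponent has a non-trivial left $3$-Engel element.
\end{theo}

\begin{theo}\label{t2}
Every $5$-finite group of prime exponent is locally finite.
\end{theo}

From Ren and Yue \cite{RY} we take the idea of finding such elements through the action on abelian subgroups, together with Lemma \ref{faith}. The outline of our argument goes back to Kostrikin's construction of sandwich elements in Engel Lie algebras \cite{Ko}: one lowers an index of nilpotence to $3$, and then passes from $3$ to $2$ by linearising a nil identity. Lemmas \ref{step} and \ref{jordan} are variants of these two steps.

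The difficulty is that each step uses up a new generator. We overcome this by showing that all the generators used so far can be discarded at the price of doubling the index, whereas two steps reduce the index by a factor of about $9/25$. A generation theorem for Kac--Moody groups is then used to turn Lie elements back into group elements.

There are two further consequences, both proved in Section 4.

{\bf Theorem A}. {\it For every prime $p$, the Kostrikin variety of exponent $p$ is defined by finitely many laws in five variables. If the free Burnside group $B(5,p)$ is finite, then $B(m,p)$ is finite for all $m$.}

{\bf Theorem B}. {\it Let $H$ be a $5$-finite $p$-group in which every $2$-generator subgroup is either regular or $p$-Engel. Then $H$ is locally finite.}

{\bf Remark}. No bound on the exponent is assumed in Theorem B.

\section{The action on abelian subgroups}

In groups of exponent $2$ or $3$ all elements are left $3$-Engel. We thus suppose, until the proof of Theorem \ref{t1} is complete, that $G$ is a counterexample to it. So $G\neq 1$ is a $5$-finite group of exponent $p\geq 5$ with no non-trivial left $3$-Engel element.

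{\bf Definition}. Let $F$ be a finite subgroup of $G$. An {\it $F$-module} is an abelian subgroup of $G$ normalised by $F$, viewed as a right $\F F$-module by conjugation. We let $R(F)$ be the quotient of $\F F$ by the ideal of elements that annihilate every $F$-module.

We use the same letter for an element of $F$ and for its image in $R(F)$. For $X,Y\in R(F)$ and $f\in F$ we write $[X,Y]=XY-YX$ and $X^{f}=f^{-1}Xf$. If $F\leq F'$ then every $F'$-module is an $F$-module, so the inclusion induces a homomorphism $R(F)\to R(F')$. Hence {\it a relation that holds in $R(F)$ also holds in $R(F')$}. This will be used constantly.

Let $x\in F$ and let $v$ belong to an $F$-module. From $(xv)^{p}=x^{p}=1$ we get $v(1+x+\cdots +x^{p-1})=0$, and thus
\begin{equation}\label{e1}
(x-1)^{p-1}=0\quad\mbox{in }R(F).
\end{equation}
We can therefore define $\log x\in R(F)$ by the usual series, cut off after degree $p-2$. With the exponential series cut off in the same way, $x^{s}=\exp (s\log x)$ for $s\in \F$.

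{\bf Definition}. The {\it index of $x$ over $F$} is the least $N$ such that $(x-1)^{N}=0$ in $R(F)$, or equivalently $(\log x)^{N}=0$.

\begin{prop}\label{cubic}
Some non-trivial element of $G$ has index at most $3$ over a $2$-generator subgroup containing it.
\end{prop}

The proof needs four lemmas. The first is the argument of \cite[Lemma 3.2]{RY}, which we repeat so as to keep count of the generators. It applies to any group.

\begin{lemm}\label{faith}
Let $F$ be a subgroup of a group $H$ such that $\langle F,g\rangle$ is a finite $p$-group for all $g\in H$. Let $c\in Z(F)$ and suppose that $\langle c\rangle^{H}$ is non-abelian. Then $c$ has a conjugate $v$ such that $[c,v]\neq 1$ and $\langle v\rangle^{F}$ is abelian.
\end{lemm}
{\bf Proof}\ \ Among the $g\in H$ with $[c,c^{g}]\neq 1$, pick one for which $L=\langle F,g\rangle$ has least order. As $g\notin F$, there is a maximal subgroup $D$ of $L$ containing $F$, and $D$ is normal in $L$. For $f\in F$ we have $h=gfg^{-1}\in D$, so $[c,c^{h}]=1$ by minimality. Conjugating by $g$ gives $[c^{g},c^{gf}]=1$, and we can take $v=c^{g}$. $\Box$

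\begin{lemm}\label{log}
Let $F$ be a finite subgroup of $G$.

(1) If $F$ is a $4$-generator group, then the map $F\to R(F)$ is injective, and hence so is $\log$.

(2) Let $V\leq F$ be abelian and let $I$ be the span in $R(F)$ of the elements $v-1$, $v\in V$. Then $I^{p-1}=0$, and $\log (vw)=\log v+\log w$ for $v,w\in V$.
\end{lemm}
{\bf Proof}\ \ (1) A non-trivial kernel would contain some $1\neq c\in Z(F)$. As $c$ is not left $3$-Engel, $\langle c\rangle^{G}$ is non-abelian. Since $G$ is $5$-finite, Lemma \ref{faith} gives an $F$-module on which $c$ acts non-trivially, a contradiction.

(2) Let $v_{1},\ldots ,v_{p-1}\in V$. For $S\subseteq\{1,\ldots ,p-1\}$, applying (\ref{e1}) to $\prod_{i\in S}v_{i}$ shows that $(\sum_{i\in S}(v_{i}-1))^{p-1}\in I^{p}$. The alternating sum over all $S$ gives $(p-1)!\prod_{i}(v_{i}-1)\in I^{p}$. Thus $I^{p-1}=I^{p}$, and this is zero since $I$ is nilpotent. The second claim now follows from the formal identity for $\log$ in commuting variables, read modulo terms of degree $p-1$. $\Box$

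\begin{lemm}\label{step}
Suppose that some element $z$ of a $4$-generator subgroup $F$ has index $N\geq 4$ over $F$. Then there is $v\in G$ such that $F'=\langle F,v\rangle$ has a non-trivial element of index at most $\lceil 3N/5\rceil$ over $F'$.
\end{lemm}
{\bf Proof}\ \ Let $Z=\log z$ and choose $v$ in an $F$-module with $vZ^{N-1}\neq 0$. Then $V=\langle v\rangle^{F}$ is an abelian normal subgroup of the finite group $F'$. For $0\leq j\leq N-1$ let $v_{j}=vZ^{N-1-j}\in V$ and $Y_{j}=\log v_{j}\in R(F')$. As $v_{0}\neq 1$, it suffices to show that $Y_{0}^{K}=0$, where $K=\lceil 3N/5\rceil$.

Let ${\cal A}$ be the span of $V$ in $R(F')$. This is a commutative algebra normalised by $z$. Let ${\cal B}$ be the span of the functions $\F\to {\cal A}$ of the form
$$s\mapsto z^{-s}Yz^{s}\,Y'\qquad (Y,Y'\in {\cal A}).$$
As ${\cal A}$ is commutative, ${\cal B}$ is closed under products. It also contains the constant functions.

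\underline{Step 1}. The function $Y_{0}^{K}s^{N}$ belongs to ${\cal B}$.

By Lemma \ref{log}(2) we have $z^{-s}Y_{j}z^{s}=\log (v_{j}\exp (sZ))=\sum_{i=0}^{j}Y_{j-i}s^{i}/i!$. Subtracting $Y_{j}$, we see that ${\cal B}$ contains
\begin{align*}
\Delta_{1}&=Y_{0}s, &
\Delta_{3}&=Y_{2}s+\tfrac12 Y_{1}s^{2}+\tfrac16 Y_{0}s^{3},\\
\Delta_{2}&=Y_{1}s+\tfrac12 Y_{0}s^{2}, &
\Delta_{4}&=Y_{3}s+\tfrac12 Y_{2}s^{2}+\tfrac16 Y_{1}s^{3}+\tfrac1{24}Y_{0}s^{4},
\end{align*}
the last provided that $N\geq 5$. Hence ${\cal B}$ contains
$$\Theta=6\Delta_{1}\Delta_{2}-12Y_{0}\Delta_{3}+12Y_{2}\Delta_{1}=Y_{0}^{2}s^{3}$$
and, when $N\geq 5$, also
$$\Psi=4\Delta_{2}\Theta-24Y_{0}\Delta_{1}\Delta_{4}+24Y_{3}\Delta_{1}^{2}+12Y_{2}\Theta=Y_{0}^{3}s^{5}.$$
Write $N=5i+r$ with $0\leq r\leq 4$. Then $Y_{0}^{K}s^{N}$ is $\Psi^{i}$ multiplied by $1$, $\Delta_{1}$, $\Delta_{1}^{2}$, $\Theta$ or $\Theta\Delta_{1}$, according as $r$ is $0,1,2,3$ or $4$.

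\underline{Step 2}. $Y_{0}^{K}=0$.

As $Z^{N}=0$, the function $z^{s}$ is a polynomial in $s$ of degree less than $N$. For $f\in {\cal B}$, the function $z^{s}f(s)$ is a sum of functions $Yz^{s}Y'$, so it too is a polynomial of degree less than $N$. By Step 1 this applies to
$$z^{s}Y_{0}^{K}s^{N}=\sum_{i=0}^{N-1}\frac{1}{i!}Z^{i}Y_{0}^{K}s^{N+i}.$$
Recall that $N\leq p-1$. When we reduce the right side using $s^{p}=s$, an exponent $N+i\geq p$ is replaced by $N+i-p+1\leq 2N-p<N$. The coefficient of $s^{N}$ in the reduced polynomial is therefore $Y_{0}^{K}$. A function on $\F$ is represented by only one polynomial of degree less than $p$, so $Y_{0}^{K}=0$. $\Box$

The next lemma allows us to discard the extra generators.

\begin{lemm}\label{discard}
If $b$ has index at most $N$ over a $3$-generator subgroup $F$, then $b$ has index at most $2N-1$ over $\langle b\rangle$.
\end{lemm}
{\bf Proof}\ \ Let $v$ belong to a $\langle b\rangle$-module, and put $V=\langle v\rangle^{\langle b\rangle}$ and $F'=\langle F,v\rangle$. By Lemma \ref{log}, the map $\log :V\to R(F')$ is an embedding of $\F\langle b\rangle$-modules, where $b$ acts on $R(F')$ by conjugation. Let $D=b-1$. For $X\in R(F')$ we have $X^{b}-X=b^{-1}(XD-DX)$, and $D^{N}=0$. So the map $X\mapsto X^{b}-X$ has $(2N-1)$th power zero, and $v(b-1)^{2N-1}=0$. $\Box$

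{\bf Proof of Proposition \ref{cubic}}\ \ Choose $z\neq 1$ so that its index $N$ over $\langle z\rangle$ is as small as possible, and suppose that $N\geq 6$. Apply Lemma \ref{step} twice, omitting the second application if the index is already at most $3$. As $\lceil 3n/5\rceil\leq (3n+4)/5$, we obtain a non-trivial element of index
$$M\leq \max\{3,\,(9N+32)/25\}$$
over a $3$-generator subgroup. But then $2M-1<N$, and Lemma \ref{discard} contradicts the choice of $z$. Hence $N\leq 5$. If $N\leq 3$ we are done, and otherwise one application of Lemma \ref{step} finishes the proof. $\Box$

\section{Elements of index two}

Suppose that $a\in F$ has index at most $3$ over $F$, and let $A=\log a$. Write $[X,_{n}A]$ for $[X,A,\ldots ,A]$ with $n$ copies of $A$. As $A^{3}=0$, we have for $X\in R(F)$
$$[X,_{3}A]=3(A^{2}XA-AXA^{2}),\quad [X,_{4}A]=6A^{2}XA^{2},\quad [X,_{5}A]=0.$$
Since $p\geq 5$, it follows that
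\begin{equation}\label{e2}
X^{a}=\sum_{n=0}^{4}\frac{1}{n!}[X,_{n}A],
\end{equation}
and that the map $X\mapsto [X,A]$ is the logarithm of conjugation by $a$. This has two consequences. Firstly, the span $L_{F}(A)$ of the $F$-conjugates of $A$ is a Lie subalgebra of $R(F)$. Secondly, if $V$ is an abelian normal subgroup of $F$, then Lemma \ref{log}(2) gives
\begin{equation}\label{e3}
[\log v,X]=\log (vX)\qquad (v\in V,\ X\in L_{F}(A)).
\end{equation}

\begin{prop}\label{quad}
Let $a\neq 1$ have index at most $3$ over a $2$-generator subgroup $F$. Then there is $g\in G$ such that $\langle F,g\rangle$ has a non-trivial element of index at most $2$ over $\langle F,g\rangle$.
\end{prop}

We prepare for the proof with three lemmas, all of which will be used again in Section 4.

\begin{lemm}\label{engel}
Let $a\neq 1$ have index at most $3$ over a $3$-generator subgroup $F$, and let $A=\log a$. Then there is $g\in G$ such that $[A^{g},A,A]\neq 0$ in $R(\langle F,g\rangle)$.
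\end{lemm}
{\bf Proof}\ \ Suppose not. Let $g\in G$, $b=a^{g}$ and $B=A^{g}$. In $R(\langle F,g\rangle)$ we have $[B,A,A]=0$. Conjugating the relation for $g^{-1}$ by $g$ gives $[A,B,B]=0$. By (\ref{e2}), the logarithm of $a^{b^{-1}}$ is $A-[A,B]$, and this commutes with $A$. By Lemma \ref{log}(1), $a^{b^{-1}}$ commutes with $a$ in $G$. Hence $[g,a,a,a]=[b^{-1},a,a]^{a}=1$. So $a$ is left $3$-Engel, contrary to our assumption on $G$. $\Box$

A word in $A$ and $B$ has {\it bidegree} $(i,j)$ if it contains $i$ letters $A$ and $j$ letters $B$. Its {\it excess} is then $i-j$.

\begin{lemm}\label{expo}
Let $a,b\in F$ have index at most $3$ over $F$, and let $A=\log a$ and $B=\log b$. Let $W\in R(F)$ be the value at $A,B$ of a Lie polynomial that is homogeneous of bidegree $(i,j)$. Then there are $W_{2},W_{3},\ldots\in R(F)$, with $W_{n}$ a linear combination of words of bidegree $(ni,nj)$, such that for each $\lambda\in\F$ the finite sum
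$$1+\lambda W+\lambda^{2}W_{2}+\lambda^{3}W_{3}+\cdots$$
is the image of an element of $\langle a,b\rangle$.
\end{lemm}
{\bf Proof}\ \ Let $\mathfrak{n}$ be the Lie algebra over $\mathbb{Q}$ with generators $e_{1},e_{2}$ and relations $[e_{2},_{5}e_{1}]=[e_{1},_{5}e_{2}]=0$. This is the positive part of the Kac--Moody algebra whose $2\times 2$ Cartan matrix has both off-diagonal entries $-4$. Let ${\cal U}$ be the subring of its enveloping algebra generated by the elements $e_{k}^{n}/n!$, graded by bidegree. Let $\widehat{\cal U}$ be the completion of ${\cal U}\otimes\F$ with respect to degree.

The positive unipotent group $\mathfrak{U}=\mathfrak{U}^{ma+}(\F)$ of Mathieu and Rousseau is a closed subgroup of the unit group of $\widehat{\cal U}$, and it contains $\exp e_{k}=\sum_{n}e_{k}^{n}/n!$. We need two known facts about it.

(K1) If $w\in\mathfrak{n}\cap {\cal U}$ is homogeneous of bidegree $\alpha$, then there are $w^{[n]}\in {\cal U}$ of bidegree $n\alpha$, with $w^{[0]}=1$ and $w^{[1]}=w$, such that $\sum_{n}\lambda^{n}w^{[n]}\in\mathfrak{U}$ for all $\lambda\in\F$. These are the twisted exponentials; see \cite[\S\S 2, 3]{Ro} or \cite[\S 8.5]{Ma}.

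(K2) If $p$ is larger than the absolute values of the off-diagonal entries of the Cartan matrix, then $\mathfrak{U}$ is topologically generated by $\exp e_{1}$ and $\exp e_{2}$. See \cite[Theorem 2.2]{CR}, and also \cite[\S 6]{Ro}. This applies here because $p\geq 5$.

Let $S$ be the associative algebra over $\mathbb{Z}_{(p)}$ with generators $x_{1},x_{2}$ and relations $x_{1}^{3}=x_{2}^{3}=0$. It has a basis of words, so it embeds in $S\otimes\mathbb{Q}$. The defining relations of $\mathfrak{n}$ hold for $x_{1},x_{2}$, so $e_{k}\mapsto x_{k}$ defines a graded homomorphism from the enveloping algebra of $\mathfrak{n}$ to $S\otimes\mathbb{Q}$. As $p$ is odd, this maps ${\cal U}$ into $S$.

Compose it with the homomorphism $S\to R(F)$ that sends $x_{1},x_{2}$ to $A,B$. All sufficiently long words in $A,B$ vanish, because $F$ is a finite $p$-group. We thus get a continuous homomorphism $\widehat{\cal U}\to R(F)$ sending $\exp e_{1}$ and $\exp e_{2}$ to $a$ and $b$. By (K2) it maps $\mathfrak{U}$ onto the image of $\langle a,b\rangle$. Now lift the given Lie polynomial to one with integer coefficients, and apply (K1) to its value at $e_{1},e_{2}$. $\Box$

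{\bf Definition}. Let $A$ be a fixed element of a Lie algebra $L$ over $\F$. For $X\in L$ put
$$P_{1}(X)=X,\qquad P_{j+1}(X)=\tfrac12 [P_{j}(X),A,X],\qquad Z_{j}(X)=[P_{j}(X),A,A].$$
Thus $Z_{j}(X)$ has degree $j+1$ in $A$ and degree $j$ in $X$. We write $Z_{j}'(X;Y)$ for the coefficient of $t$ in $Z_{j}(X+tY)$. It is linear in $Y$.

\begin{lemm}\label{jordan}
Suppose that $[X,_{3}A]=0$ for all $X\in L$. Let $B,Y\in L$ and $k\geq 2$ satisfy
$$Z_{k}(B)=0\quad\mbox{and}\quad Z_{k}'(B;[B,[Y,A]])=0.$$
Then $[Y,Z,Z]=0$, where $Z=Z_{k-1}(B)$.
\end{lemm}
{\bf Proof}\ \ We use the following results of Fern\'andez L\'opez, Garc\'{\i}a and G\'omez Lozano \cite[\S 2]{FGG}, valid when $p\geq 5$. The quotient $J$ of $L$ by the subspace $\{X:[X,A,A]=0\}$ is a Jordan algebra under $\overline{X}\circ\overline{Y}=\frac12\overline{[X,A,Y]}$. Its quadratic operator is given by $U_{\overline{X}}\overline{Y}=\frac14\overline{[Y,A,A,X,X]}$. Moreover
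\begin{equation}\label{e4}
[Y,[X,A,A],[X,A,A]]=[Y,A,A,X,X,A,A]\qquad (X,Y\in L).
\end{equation}
Let $u=\overline{B}$ and $y=\overline{Y}$. The image of $P_{j}(X)$ in $J$ is $\overline{X}^{\,j}$, and the image of $[B,[Y,A]]$ is $-2\,y\circ u$. The hypotheses therefore say that $u^{k}=0$ and that the coefficient of $t$ in $(u+t\,y\circ u)^{k}$ is zero.

By the Shirshov--Cohn theorem \cite{Ja}, a Jordan algebra with two generators is special. So we may compute with $u$ and $y$ in an associative algebra, where
$$0=\sum_{i=0}^{k-1}u^{i}(uy+yu)u^{k-1-i}=2\sum_{i=1}^{k-1}u^{i}yu^{k-i}.$$
Multiplying on the left by $u^{k-2}$ gives $u^{k-1}yu^{k-1}=0$. That is, $U_{u^{k-1}}y=0$ in $J$. The result follows from (\ref{e4}) with $X=P_{k-1}(B)$. $\Box$

{\bf Proof of Proposition \ref{quad}}\ \ Let $A=\log a$. There are two cases.

\underline{Case 1}. For some $g\in G$, the element $B=A^{g}$ satisfies $[B,_{3}A]\neq 0$ in $R(\langle F,g\rangle)$.

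A non-zero word with $n$ letters $B$ has at most $2n+2$ letters $A$, with equality only for $A^{2}(BA^{2})^{n}$. If $A^{2}BA^{2}\neq 0$, let $W=[B,_{4}A]$. Then $W\neq 0$, and all words of bidegree $(4n,n)$ with $n\geq 2$ vanish. If $A^{2}BA^{2}=0$, let $W=[B,_{3}A]$. Then again $W\neq 0$, and all words of bidegree $(3n,n)$ with $n\geq 2$ vanish.

Either way $W^{2}=0$, and by Lemma \ref{expo} the element $1+W$ is the image of an element of $\langle a,a^{g}\rangle$. This element is non-trivial and has index $2$ over $\langle F,g\rangle$.

\underline{Case 2}. $[A^{g},_{3}A]=0$ in $R(\langle F,g\rangle)$ for all $g\in G$.

Let $k$ be the least positive integer such that $Z_{k}(A^{g})=0$ in $R(\langle F,g\rangle)$ for all $g\in G$. Such an integer exists, because $|\langle a,a^{g}\rangle|\leq |B_{0}(2,p)|$ and so all words in $A,A^{g}$ of some fixed length vanish. By Lemma \ref{engel} we have $k\geq 2$. Choose $g$ so that, with $F_{1}=\langle F,g\rangle$ and $B=A^{g}$,
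$$Z=Z_{k-1}(B)\neq 0\quad\mbox{in }R(F_{1}).$$

\underline{Step 1}. $Z^{2}=0$ in $R(F_{1})$.

Let $v$ belong to an $F_{1}$-module. Put $V=\langle v\rangle^{F_{1}}$ and $F'=\langle F_{1},v\rangle$. Then $V$ is an abelian normal subgroup of the $4$-generator group $F'$. We work in $R(F')$.

By (\ref{e3}), $L=L_{F'}(A)+\log V$ is a Lie subalgebra. We have $[X,_{3}A]=0$ for $X\in L_{F'}(A)$ by the hypothesis of Case 2. The same holds for $X\in\log V$, by (\ref{e3}) and $A^{3}=0$.

Let $w\in V$ and $T=\log w$. By the definition of $k$, applied to $gw^{\lambda}$, we have
$$Z_{k}\big(\exp(-\lambda T)\,B\exp (\lambda T)\big)=0\qquad (\lambda\in\F).$$
Expand the left side as a polynomial in $\lambda$. The coefficient of $\lambda^{n}$ lies in ${\cal I}^{n}$, where ${\cal I}$ is the ideal of $R(F')$ generated by the elements $x-1$ with $x\in V$. As $V$ is normal in $F'$, Lemma \ref{log}(2) shows that ${\cal I}^{p-1}=0$. So the polynomial has degree less than $p$, and all its coefficients vanish. In particular $Z_{k}'(B;[B,T])=0$.

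Let $Y=\log v$. Taking $w=vA$ we have $T=[Y,A]$, and Lemma \ref{jordan} gives $[Y,Z,Z]=0$. By (\ref{e3}) this says that $\log (vZ^{2})=0$. Hence $vZ^{2}=0$ by Lemma \ref{log}(1). As $v$ was arbitrary, Step 1 follows.

\underline{Step 2}. All words in $A,B$ of excess at least $3$ vanish in $R(F_{1})$.

In such a word, take a shortest subword of excess at least $3$. It has excess exactly $3$, and each of its proper non-empty initial segments has excess $1$ or $2$. It is therefore $A^{2}(BA)^{j}A$ for some $j\geq 0$. Now $[B,_{3}A]=0$ means that $A^{2}BA=ABA^{2}$. Thus $A^{2}(BA)^{j}A=(AB)^{j}A^{3}=0$.

\underline{Step 3}. $F_{1}$ has a non-trivial element of index $2$ over $F_{1}$.

The Lie polynomial $Z$ has bidegree $(k,k-1)$. By Lemma \ref{expo} and Step 2, both $1+Z+W_{2}$ and $1-Z+W_{2}$ are images of elements of $F_{1}$, where $W_{2}$ is a linear combination of words of excess $2$. By Steps 1 and 2 we have $(\pm Z+W_{2})^{2}=0$. As $Z\neq 0$ and $p$ is odd, at least one of $\pm Z+W_{2}$ is non-zero. $\Box$

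\section{Local finiteness of $5$-finite groups}

We can now put the pieces together.

{\bf Theorem \ref{t1}}\ \ {\it Every non-trivial $5$-finite group of prime exponent has a non-trivial left $3$-Engel element.}

{\bf Proof}\ \ We derive a contradiction from the assumptions on $G$ made in Section 2.

\underline{Step 1}. Some $c\neq 1$ has index at most $2$ over a $2$-generator subgroup $F$.

Propositions \ref{cubic} and \ref{quad} give a non-trivial element $a$ of index at most $2$ over a $3$-generator subgroup. By Lemma \ref{discard}, $a$ has index at most $3$ over $\langle a\rangle$. Applying Proposition \ref{quad} once more, now to the subgroup $\langle a\rangle$, we get $c$ and $F$.

Let $C=\log c=c-1$. From now on the polynomials $Z_{j}$ are formed with $C$ in place of $A$. As $C^{2}=0$, we have $[X,C,C]=-2CXC$ and $[X,_{3}C]=0$ for every $X$, and an easy induction gives
$$Z_{j}(X)=-2(CX)^{j}C.$$
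Let $k$ be the least positive integer such that $Z_{k}(C^{g})=0$ in $R(\langle F,g\rangle)$ for all $g\in G$.

\underline{Step 2}. The integer $k$ exists, and $2\leq k\leq (p-1)/2$.

Let $B=C^{g}$ and $x=cc^{g}=(1+C)(1+B)$. Then $x+x^{-1}-2=CB+BC$, so $(x-1)^{2}=x(CB+BC)$, and the two factors on the right commute. By (\ref{e1}) we get $(CB+BC)^{(p-1)/2}=0$. Multiplying on the right by $C$ gives $(CB)^{(p-1)/2}C=0$. The lower bound is Lemma \ref{engel}.

Now choose $g$ so that, with $F_{1}=\langle F,g\rangle$ and $B=C^{g}$, we have $Z=Z_{k-1}(B)\neq 0$ in $R(F_{1})$. Clearly $Z^{2}=0$. A word in $C,B$ of excess at least $2$ contains $C^{2}$ and so vanishes. By Lemma \ref{expo}, $1+Z$ is thus the image of some $z\in F_{1}$. This element is non-trivial, has index $2$ over $F_{1}$, and satisfies $\log z=Z$.

\underline{Step 3}. $[Z^{h},Z,Z]=0$ in $R(\langle F_{1},h\rangle)$ for all $h\in G$.

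Let $F'=\langle F_{1},h\rangle$ and $L=L_{F'}(C)$. Let $f\in F'$ and $T=C^{f}$. Conjugating $B$ by $(c^{f})^{\lambda}=1+\lambda T$ gives an $F'$-conjugate of $C$, and so
$$Z_{k}(B+\lambda [B,T]-\lambda^{2}TBT)=0\qquad (\lambda\in\F).$$
By Step 2 the left side is a polynomial in $\lambda$ of degree at most $2k\leq p-1$, so all its coefficients vanish. Hence $Z_{k}'(B;[B,T])=0$, and by linearity this holds for all $T\in L$.

The Lie algebra $L$ is invariant under $F'$ and contains $Z$. It therefore contains $Y=Z^{h}$ and $[Y,C]$. Taking $T=[Y,C]$, Lemma \ref{jordan} gives $[Z^{h},Z,Z]=0$.

As $F_{1}$ is a $3$-generator group, Step 3 contradicts Lemma \ref{engel} applied to $z$. This proves the theorem. $\Box$

{\bf Proof of Theorem \ref{t2}}\ \ We may assume that the exponent $p$ is odd. Let $H$ be a $5$-finite group of exponent $p$, and let $K$ be its largest locally finite normal subgroup. An extension of a locally finite group by a locally finite group is locally finite, so $H/K$ has no non-trivial locally finite normal subgroup.

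If $H/K\neq 1$, then by Theorem \ref{t1} it has a non-trivial left $3$-Engel element. By \cite{JT} the normal closure of this element is locally nilpotent. Being periodic, it is locally finite, which is a contradiction. Hence $H=K$. $\Box$

{\bf Proof of Theorem A}\ \ The finite group $B_{0}(5,p)$ is the free group of rank $5$ in the Kostrikin variety. Take a finite presentation of it on its free generators. The relators are laws of the variety. In any group that satisfies these laws, each $5$-generator subgroup is a quotient of $B_{0}(5,p)$. By Theorem \ref{t2}, such a group belongs to the variety.

If $B(5,p)$ is finite then every group of exponent $p$ is $5$-finite, and the second statement follows from Theorem \ref{t2}. $\Box$

{\bf Proof of Theorem B}\ \ The hypotheses pass to quotients. As above, we may assume that $H$ has no non-trivial locally finite normal subgroup, and hence no non-trivial abelian normal subgroup. By Theorem \ref{t2} it suffices to show that $H$ has no element $x$ of order $p^{2}$.

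Given such an $x$, apply Lemma \ref{faith} to $F=\langle x\rangle$ and $c=x^{p}$. We get an element $v$ such that $V=\langle v\rangle^{F}$ is elementary abelian and
$$v(x-1)^{p}=v(c-1)\neq 0.$$
So $\langle x,v\rangle$ is not $p$-Engel, and must be regular. As $\langle x,v\rangle'\leq V$ has exponent $p$, regularity gives $(xv)^{p}=x^{p}$. This says that $v(x-1)^{p-1}=0$, a contradiction. $\Box$

{\bf Remark}. We do not know whether $5$ can be replaced by a smaller number, as it can when $p=5$. Nor have we settled whether the function $r$ of Ren and Yue can be taken to be constant over all exponents. Our argument does not reach composite exponents, because it rests on (\ref{e1}), which is what makes the logarithm additive on abelian subgroups.

\end{document}
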